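\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{\textbf{Theorem}}
\newtheorem{lem}{\textbf{Lemma}}
\newtheorem{prop}{\textbf{Proposition}}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\PGSp}{\mathrm{PGSp}}
\newcommand{\GO}{\mathrm{GO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\St}{\mathrm{St}}

\title{\textbf{Level-lowering for $\GSp(4)$ without base change}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

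\begin{abstract}
We prove the analogue of Ribet's level-lowering theorem for $\GSp(4)$ over an arbitrary totally real field. Let $\ell$ be odd, and let $\Pi$ be a cohomological cusp form whose mod $\ell$ Galois representation satisfies the Taylor-Wiles hypothesis. We show that every inertial type away from $\ell$ which is possible locally occurs in a congruent form over the same field, of the same weight, and of the same level elsewhere. In particular, the level away from $\ell$ can be brought down to the Artin conductor. There is no hypothesis at the places above $\ell$, and none at the places where the level changes. The new ingredient is a parity argument for self-dual patched modules, which does the work of Ihara's lemma.
\footnote{\emph{2020 Mathematics Subject Classification}: 11F33, 11F46, 11F70, 11F80}
\end{abstract}

\section{Introduction}

An odd prime $\ell$ and an isomorphism $\bar{\Q}_\ell\simeq\C$ are fixed for the whole paper. Coefficients lie in a finite extension $E/\Q_\ell$, with integers $\OO$, uniformizer $\lambda$ and residue field $k$. We enlarge $E$ when convenient, so that the irreducible components we meet are geometrically irreducible. We write $\Gamma_K$ for the absolute Galois group of $K$ and $\epsilon$ for the cyclotomic character. At a finite place $v$, the inertia group is $I_v$ and the norm is $q_v$. Frobenius elements are geometric.

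\medskip

\noindent If the mod $\ell$ representation of a newform is less ramified than the form itself, one expects a congruent form of smaller level. For $\GL_2$ over $\Q$ this is Ribet's theorem [Ri2], and Diamond and Taylor [DT] went on to find all inertial types which occur among the congruent forms. Skinner and Wiles [SW] saw that the problem is far easier if a solvable extension of the ground field is allowed. Sorensen [Sor, Theorem C] carried their argument over to $\GSp_4$. He takes $\ell>3$, a totally real field of even degree, a cusp form with irreducible residual representation, and a place $w$ with $q_w\equiv1$ (mod $\ell$) where the form is Iwahori-spherical. He obtains a congruent form which is a tame principal series at $w$. The level drops only after a further base change.

\medskip

\noindent Two methods have since been used over the ground field itself. The first is geometric. Van Hoften [vH] and Wang [Wan] lower paramodular level at a prime of $\Q$, under additional hypotheses. The second is the method of Khare and Wintenberger [KW], developed in higher rank by Gee [Gee] and in [BLGGT, Theorem 4.4.1], and for $\GSp_4$ in [GG] and [Yam]. It requires a lift which is ordinary or potentially diagonalizable above $\ell$. That is a serious restriction on the weight and on the level at $\ell$; see [BLL] for recent progress in dimension three. More general conditions at $\ell$ are allowed in [CEG], in dimension two or odd dimension, and in [EGPZ], in dimension two. The lifts constructed in those two papers are not shown to be automorphic over the given field.

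\medskip

\noindent In this paper we remove both the base change and the restrictions at $\ell$. The main result is Theorem C. It is deduced from two results in arbitrary rank, which we state first.

\medskip

\noindent Let $F$ be totally real or CM. Let $\pi$ be a regular algebraic, cuspidal, polarized automorphic representation of $\GL_n(\A_F)$, $n\geq2$, as in [BLGGT, \S2.1]. It has a Galois representation
$$
r_\pi:\Gamma_F\rightarrow\GL_n(\OO),\qquad r_\pi^c\simeq r_\pi^\vee\otimes\mu,
$$
which is de Rham with distinct Hodge-Tate weights. At every finite $v$ its Weil-Deligne representation is pure, and the Frobenius-semisimplification is the parameter of $\pi_v\otimes|\det|^{(1-n)/2}$ ([Ca1], [Ca2]). For $v|\ell$, choose an extension of $F_v$ over which $r_\pi$ is semistable. Consider Kisin's reduced $\OO$-flat space of lifts of $\bar r_\pi|_{\Gamma_{F_v}}$ which are semistable over this extension, with the Hodge-Tate weights of $r_\pi$ [Kis]. Pure points are regular [All, Theorem 1.2.7]. Hence $r_\pi$ lies on a single irreducible component, which we call $C_v(\pi)$.

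We use the word \emph{adequate} as in [Th1, \S2]. An adequate subgroup of $\GL_n(k)$ is absolutely irreducible. The converse holds for $\ell\geq2(n+1)$, by the appendix to [Th1].

\medskip

\noindent\textbf{Theorem A.}
{\it Suppose $\zeta_\ell\notin F$ and $\bar r_\pi(\Gamma_{F(\zeta_\ell)})$ is adequate. Let $A$ be a complete Noetherian local $\OO$-algebra with residue field $k$, and let $r:\Gamma_F\rightarrow\GL_n(A)$ be a lift of $\bar r_\pi$ such that:
\begin{itemize}
\item $r$ is unramified almost everywhere, and $r^c\simeq r^\vee\otimes\mu$,
\item $r|_{\Gamma_{F_v}}$ is an $A$-point of $C_v(\pi)$ for each $v|\ell$.
\end{itemize}
Then the closed subalgebra of $A$ generated by the traces of $r$ is finite over $\OO$. If $A=\OO$, then $r$ is automorphic.}

\medskip

\noindent Unlike the minimal lifting theorem [Th1, Theorem 7.1], this asks for no relation between $r$ and $r_\pi$ away from $\ell$.

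Now let $F$ be totally real. Let $\sG$ be $\GSp_n$ for even $n$, and $\GO_n$ for odd $n$. Write $\sG'$ for the derived group and $\mathrm{ab}:\sG\rightarrow\sG/\sG'$ for the projection. The odd case is the one relevant to standard transfers of Siegel modular forms of any genus.

\medskip

\noindent\textbf{Theorem B.}
{\it Suppose $r_\pi$ takes values in $\sG(\OO)$, with similitude $\mu$, and $\bar r_\pi(\Gamma_{F(\zeta_\ell)})$ is adequate. Let $\Sigma$ be a finite set of finite places prime to $\ell$. For $w\in\Sigma$ let $\rho_w:\Gamma_{F_w}\rightarrow\sG(\OO)$ be a lift of $\bar r_\pi|_{\Gamma_{F_w}}$ with $\mathrm{ab}\circ\rho_w=\mathrm{ab}\circ r_\pi$. Then $\bar r_\pi$ has an automorphic lift $r_{\widetilde\pi}:\Gamma_F\rightarrow\sG(\bar\Z_\ell)$ such that:
\begin{itemize}
\item $\widetilde\pi$ has the weight of $\pi$, and $\mathrm{ab}\circ r_{\widetilde\pi}=\mathrm{ab}\circ r_\pi$,
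\item $r_{\widetilde\pi}|_{I_w}\simeq\rho_w|_{I_w}$ over $\bar\Q_\ell$ for $w\in\Sigma$,
\item at each finite $v\notin\Sigma$, the representations $r_{\widetilde\pi}$ and $r_\pi$ lie on a common irreducible component of the space of $\sG$-valued lifts with this abelianization (potentially semistable of fixed type if $v|\ell$).
\end{itemize}}

\medskip

\noindent Finally, let $\Pi$ be a cuspidal automorphic representation of $\GSp_4(\A_F)$ with central character $\omega$, such that $\Pi_\infty$ is a cohomological discrete series representation. We normalize its Galois representation $\rho_{\Pi,\ell}$ to have similitude $\omega\epsilon^{-3}$. The conductor of $\Pi_v$ means that of its four-dimensional $L$-parameter.

\medskip

\noindent\textbf{Theorem C.}
{\it Let $F$ be any totally real field, and suppose $\bar\rho_{\Pi,\ell}(\Gamma_{F(\zeta_\ell)})$ is adequate. Let $\Sigma$ be a finite set of finite places prime to $\ell$. For $w\in\Sigma$ let $\rho_w:\Gamma_{F_w}\rightarrow\GSp_4(\bar\Z_\ell)$ be a lift of $\bar\rho_{\Pi,\ell}|_{\Gamma_{F_w}}$ with similitude $\omega\epsilon^{-3}$. At the other finite places, let $K_v$ be any compact open subgroup with $\Pi_v^{K_v}\neq0$. Then $\GSp_4(\A_F)$ has a cuspidal automorphic representation $\widetilde\Pi$, with central character $\omega$ and $\widetilde\Pi_\infty=\Pi_\infty$, such that:
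\begin{itemize}
\item $\bar\rho_{\widetilde\Pi,\ell}\simeq\bar\rho_{\Pi,\ell}$,
\item $\rho_{\widetilde\Pi,\ell}|_{I_w}\simeq\rho_w|_{I_w}$ over $\bar\Q_\ell$ for $w\in\Sigma$,
\item $\widetilde\Pi_v^{K_v}\neq0$, and $\widetilde\Pi_v$ has the conductor of $\Pi_v$, for all finite $v\notin\Sigma$.
\end{itemize}
In particular, if $\bar\rho_{\Pi,\ell}$ and $\omega$ are unramified at $w\in\Sigma$, one can take $\widetilde\Pi_w$ unramified.}

\medskip

\noindent This gives the level part of Serre's conjecture for $\PGSp_4$.

\medskip

\noindent\textbf{Corollary.}
{\it Let $\Pi$ be as in Theorem C, with $\omega=1$. Let $\mathfrak N$ be the prime-to-$\ell$ Artin conductor of $\bar\rho_{\Pi,\ell}$, and let $\mathfrak L$ be the $\ell$-part of the conductor of $\Pi$. Then $\bar\rho_{\Pi,\ell}$ arises from cusp forms on $\PGSp_4(\A_F)$
\begin{itemize}
\item[(a)] of conductor $\mathfrak{NL}$, with the infinity type of $\Pi$,
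\item[(b)] of conductor exactly $\mathfrak N$, in some cohomological weight.
\end{itemize}}

\medskip

\noindent Within the packets of these forms one may choose the member which is holomorphic at infinity and generic at the finite places. It contains a paramodular newform in the sense of [RS].

The hypothesis on the residual image is stronger than the irreducibility assumed in [Sor]. For $\ell\geq11$ the only irreducible representations excluded are those induced from the quadratic subextension of $F(\zeta_\ell)/F$. We prove nothing in the excluded cases. Some such hypothesis is needed in Theorem B: for $n=2$ and $\ell=3$, an example of Serre [Car, \S4.4] shows that irreducibility is not enough. The passage between $\GSp_4$ and $\GL_4$ uses Arthur's classification in the form given in [GeT], and so rests on the same foundations as [Art]. Theorems A and B do not use it.

\medskip

\noindent Let us explain the proof of Theorem A. After base change and patching, the components of the deformation space are products $C\times D$. Here $C$ records the behaviour above $\ell$, and $D$ records the unipotent monodromy at the bad places. Let $\ZZ(D)$ be the set of $C$ for which $C\times D$ is automorphic. We must show that $\ZZ(D)$ does not depend on $D$. Taylor's Ihara avoidance [Ta1] is an argument modulo $\ell$, and cannot tell apart components with the same reduction. Combined with a formula of Shotton [Sho], it only compares the reductions of the sets $\ZZ(D)$, as cycles. This is enough if one also has inclusions between the sets, and we obtain these from a parity argument.

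The patched module is self-dual and has multiplicity one. If the level could not be raised along $C$, then the function $q\alpha-\beta$, for two Frobenius eigenvalues $\alpha$ and $\beta$, would locally be a square up to a unit. But this function has a simple zero. The same function governs Ribet's level-raising [Ri1], where it is used together with Ihara's lemma. In higher rank that lemma is available only under extra hypotheses, see [Yan], and we do not need it. The self-duality of patched modules was exploited earlier by Manning [Man], to compute mod $\ell$ multiplicities.

\section{Local lifting rings and Hecke algebras}

In this section $K$ is a finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field of order $q$.

\subsection{A result of Saha on pure points}

Let $A$ be a geometrically integral Noetherian $E$-algebra, and let $V$ be a Weil-Deligne representation of $K$ on a finite projective $A$-module, with monodromy $N$. The generic fibre of a component of a lifting ring carries such a $V$. For $p\neq\ell$ this is Grothendieck's monodromy theorem. For potentially semistable rings it follows from [Kis, Theorem 2.5.5].

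Let $\bar A$ be the integral closure of $A$ in an algebraic closure of its fraction field. The geometric generic fibre of $V$ has Frobenius-semisimplification
\begin{equation}\label{eq:gen}
{\bigoplus}_i\,\delta_i\otimes\mathrm{unr}(a_i),
\end{equation}
where the $\delta_i$ are indecomposable and defined over $\bar E$, and $a_i\in\bar A^*$. The following is a form of the main result of [Sah].

\begin{lem}\label{lem:pure}
Let $x:\bar A\rightarrow\bar E$ be a point at which $V_x$ is pure. Then the Frobenius-semisimplification of $V_x$ is $\bigoplus_i\delta_i\otimes\mathrm{unr}(x(a_i))$. In particular, all pure points have the inertial type of the generic point, monodromy included.
\end{lem}

\begin{proof}
Over the completion of $A$ at $x$, Hensel's lemma lifts the weight decomposition of $V_x$ to a decomposition $\bigoplus V_i$ with $NV_i\subset V_{i-2}$. By purity, each $N^j:V_i\rightarrow V_{i-2j}$ is injective or surjective on the closed fibre, so it has free cokernel. Thus $V/N^jV$ is free at $x$, and the traces of the Weil group on it specialize from the generic point to $x$. These traces, for all $j$, determine a Frobenius-semisimple Weil-Deligne representation.
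\end{proof}

\subsection{Lifts of the trivial representation}

Fix $b\geq1$ with $\ell^b\geq n$, and assume from now on that $q\equiv1$ (mod $\ell^b$). The lifting ring $R_K$ of the trivial representation $\Gamma_K\rightarrow\GL_n(k)$ classifies pairs of matrices $(\Phi,\sigma)$ lifting $(1,1)$ with
$$
\Phi^{-1}\sigma\Phi=\sigma^q.
$$
Like every $n$-dimensional lifting ring with $p\neq\ell$, it is reduced, $\OO$-flat and equidimensional of dimension $1+n^2$ [Sho, Theorem 2.5]. The eigenvalues of $\sigma$ are roots of unity, so they are constant on each irreducible component. We call a component \emph{unipotent} if they all equal $1$. On its generic fibre we put $N=\log\sigma$.

Consider a point in characteristic zero where $\sigma$ is unipotent and $\Phi$ has distinct eigenvalues $\alpha_1,\ldots,\alpha_n$. A pair $(i,j)$ with $\alpha_j=q\alpha_i$ will be called a \emph{link}. The link is \emph{broken} if $N$ kills the $\alpha_j$-eigenline. The point is \emph{good} if it has no broken link.

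\begin{lem}\label{lem:node}
Let $z$ be such a point, defined together with the $\alpha_i$ over $E$. Let $x_i$ be the eigenvalue of $\Phi$ lifting $\alpha_i$ in the completed local ring at $z$. If $z$ is good, this ring is regular. If $(i,j)$ is the only broken link, the ring is
$$
E[[s,t,y_1,\ldots,y_{n^2-1}]]/(st),\qquad s=x_j-qx_i,
$$
where $t$ is the $(i,j)$ entry of $N$ in an eigenbasis.
\end{lem}

\begin{proof}
The ring classifies deformations of $(\Phi,N)$ to Artinian $E$-algebras with $\Phi^{-1}N\Phi=qN$. The eigenlines of $\Phi$ contribute $n^2-n$ free variables. In an eigenbasis the equations read $(x_j-qx_i)N_{ij}=0$. If $(i,j)$ is not a link, this says $N_{ij}=0$. If it is an unbroken link, it says $x_j=qx_i$. The links form disjoint chains, so the corresponding functions $x_j-qx_i$ are part of a coordinate system.
\end{proof}

\begin{lem}\label{lem:comp}
\begin{itemize}
\item[(a)] For each partition $\nu$ of $n$ there is exactly one unipotent component $D_\nu$ on which $N$ has generic Jordan type $\nu$. It contains a good point.
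\item[(b)] If $\nu\neq(n)$, then $D_\nu$ has a point with exactly one broken link. The branch $t=0$ at this point lies in $D_\nu$. The branch $s=0$ lies in some $D_{\nu'}$, where $\nu'$ has fewer parts than $\nu$.
\item[(c)] Given distinct $\ell^b$-th roots of unity $\zeta_1,\ldots,\zeta_n$, there is exactly one component on which $\sigma$ has these eigenvalues.
\item[(d)] Some irreducible component of the special fibre of $D_{(n)}$ lies in no other $D_\nu$.
\end{itemize}
\end{lem}

\begin{proof}
We first show that two regular $\OO$-points which are conjugate by some $g\in\GL_n(E)$ lie on the same component. Here regularity refers to the generic fibre, and is preserved by conjugation. By the Cartan decomposition, we may assume $g\in\GL_n(\OO)$ or $g=\diag(\lambda^{m_i})$. In the first case, conjugate by the universal matrix over the $\lambda$-adic completion of $\OO[\GL_n]$. In the second, conjugate by $\diag(u^{m_i})$ over $\OO\langle u,u'\rangle/(uu'-\lambda)$. The resulting pair is congruent to $(1,1)$ modulo $\lambda$; in the second case this holds because it holds at $u=1$ and at $u=\lambda$. Both rings are domains, so we have an irreducible family through the two points. The same applies over finite extensions of $E$.

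(a) Over $\OO[[a_1-1,a_2-1,\ldots]]$, with one variable for each part of $\nu$, consider the irreducible family
\begin{equation}\label{eq:fam}
\Phi={\bigoplus}_i\diag(a_i,qa_i,\ldots,q^{\nu_i-1}a_i),\qquad\sigma=\exp(\ell N_\nu),
\end{equation}
where $N_\nu$ is the nilpotent Jordan matrix of type $\nu$. It contains good points. So it lies in a unique component $D_\nu$, and the equations in Lemma \ref{lem:node} show that the generic Jordan type is $\nu$. Every good point of type $\nu$ is conjugate to a member of (\ref{eq:fam}), and therefore lies on $D_\nu$.

It remains to find a good point on an arbitrary unipotent component $D$. Take a characteristic zero point $(\Phi,N)$ of $D$ which is on no other component. With $N$ fixed, the possible $\Phi$ form a coset of the centralizer of $N$, which is smooth and irreducible. A point of this coset is good if its eigenvalues are distinct and $\dim\ker(\mathrm{Ad}\,\Phi^{-1}-q)\leq\mathrm{rank}\,N$. This is a non-empty Zariski open condition. Hence there are good points arbitrarily close to $(\Phi,N)$, and those close enough lie on $D$.

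(b) In (\ref{eq:fam}) take $a_2=q^{\nu_1}a_1$, with the other $a_i$ general. On the branch $t=0$ the Jordan type stays $\nu$. On the branch $s=0$ the first two blocks generically merge.

(c) At such a point, and in its deformations to Artinian $E$-algebras, $\sigma$ has eigenvalues $\zeta_i$ and commutes with $\Phi$. So the point is regular and conjugate to a diagonal pair. The diagonal pairs with $\sigma=\diag(\zeta_i)$ form an irreducible family.

(d) On the free $\OO[[t]]$-module $\OO[[t]][Y]/(Y^n)$, let $\sigma$ be multiplication by $1+tY$. Let $\Phi^{-1}$ be the algebra automorphism $Y\mapsto((1+tY)^q-1)/t$. This is a unipotent family of lifts, and $(\sigma-1)^{n-1}$ is nonzero modulo $\lambda$. On the other hand, $(\sigma-1)^{n-1}$ vanishes identically on $D_\nu$ for $\nu\neq(n)$.
\end{proof}

\subsection{A result of Shotton on cycles}\label{sec:sho}

Let $J\subset\GL_n(K)$ be the upper triangular Iwahori subgroup, and put
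$$
m(\nu)=n!\big/{\textstyle\prod_i}\,\nu_i!.
$$
Let $\tau$ be an irreducible generic representation with $\tau^J\neq0$, whose monodromy has type $\nu$. It is induced from unramified twists of the Steinberg representations of the $\GL_{\nu_i}(K)$. So, as a module for the finite Hecke algebra, $\tau^J$ is induced from the sign character of the parabolic subalgebra of type $\nu$. Thus $\dim\tau^J=m(\nu)$, and the sign character occurs once in $\tau^J$. This holds for every $K$, also when $p=\ell$.

Next let $\chi=\chi_1\otimes\cdots\otimes\chi_n$ be a character of $J$ given by distinct characters of the residue field, of order dividing $\ell^b$. By [Roc], an irreducible representation containing $\chi$ is a principal series induced from extensions of the $\chi_i$, and it contains $\chi$ once. Let $D_\chi$ be the corresponding component from Lemma \ref{lem:comp}(c).

For a component $D$, let $[\bar D]$ be the cycle of its special fibre.

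\begin{thm}\label{thm:sho}
$[\bar D_\chi]=\sum_\nu m(\nu)[\bar D_\nu]$.
\end{thm}

\begin{proof}
To a smooth representation $\vartheta$ of $\GL_n(\OO_K)$, Shotton attaches the sum of the components of $R_K$, each weighted by the multiplicity of $\vartheta^\vee$ in a generic representation of the corresponding inertial type. For odd $\ell$, the special fibre of this cycle depends only on the semisimplified reduction of $\vartheta$ [Sho, Theorem 4.6]. Apply this to the representations induced from the characters $1$ and $\chi^{-1}$ of $J$.
\end{proof}

\subsection{The parity lemma}\label{sec:par}

Let $\HH$ be the Hecke algebra of $(\GL_n(K),J)$ over $\OO$. It is generated by the double cosets $T_1,\ldots,T_{n-1}$ of the simple reflections, and by $\varrho^{\pm1}$, where $\varrho$ is the double coset of $\left(\begin{smallmatrix}0&1_{n-1}\\\varpi&0\end{smallmatrix}\right)$. We have $\varrho T_{i+1}=T_i\varrho$. Bernstein's commuting generators are
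$$
X_n=\varrho T_1\cdots T_{n-1},\qquad X_i=qT_i^{-1}X_{i+1}T_i^{-1}.
$$
The coefficients of $\prod_i(Y-X_i)$ are central. For irreducible $\tau$, this polynomial acts on $\tau^J$ as the characteristic polynomial of Frobenius in the parameter of $\tau\otimes|\det|^{(1-n)/2}$. From $(T_i-q)(T_i+1)=0$ one finds that the intertwiners $\varphi_i=T_iX_i-X_iT_i$ satisfy
\begin{equation}\label{eq:int}
\varphi_iX_j=X_{s_i(j)}\varphi_i,\qquad\varphi_i^2=d(X_i,X_{i+1}),\qquad d(x,y)=(qx-y)(qy-x).
\end{equation}

Let $w_0$ be the antidiagonal permutation matrix. The map $g\mapsto w_0\,{}^tg\,w_0$ preserves $J$, and induces an anti-involution $\dagger$ of $\HH$ with $T_i^\dagger=T_{n-i}$ and $\varrho^\dagger=\varrho$. We claim that
\begin{equation}\label{eq:w0}
h^\dagger T_{w_0}=T_{w_0}h\qquad\text{for $h=T_i$ and $h=X_j$.}
\end{equation}
For $T_i$ this is standard. Put $c=T_1\cdots T_{n-1}$, and let $w'$ and $w''$ be the longest elements of $\langle s_1,\ldots,s_{n-2}\rangle$ and $\langle s_2,\ldots,s_{n-1}\rangle$. Then $T_{w_0}=cT_{w'}=T_{w''}c$, and so
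$$
X_n^\dagger T_{w_0}=c\varrho T_{w''}c=cT_{w'}\varrho c=T_{w_0}X_n.
$$
The other $X_j$ follow by descending induction.

In the next lemma, $\HH_\Sigma=\bigotimes_{w\in\Sigma}\HH_w$ is a finite tensor product of such algebras.

\begin{lem}\label{lem:parity}
Let $A$ be a local domain over $E$. Let $M\neq0$ be a finite free $A$-module with an $A$-linear action of $\HH_\Sigma$. Assume:
\begin{itemize}
\item the generic fibre of $M$ is an absolutely irreducible $\HH_\Sigma$-module,
\item for each $w$, the polynomial $\prod_i(Y-X_{w,i})$ acts as $\prod_i(Y-x_{w,i})$, where the $x_{w,i}\in A^*$ are distinct in the residue field,
\item $M$ has a perfect $A$-bilinear pairing for which all $T_{w,i}$ and $X_{w,j}$ are self-adjoint.
\end{itemize}
Fix $w$, and suppose $\{x_{w,i}\}=\mathcal X\sqcup\mathcal Y$ with $d(x,y)\neq0$ for all $x\in\mathcal X$, $y\in\mathcal Y$. Then each such $d(x,y)$ is a unit times a square in $A$.
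\end{lem}

\begin{proof}
By the second assumption, $M$ is the direct sum of the joint eigenspaces $M_{\mathbf x}$ of the $X_{w,j}$. Here the weight $\mathbf x$ consists of an ordering of the $x_{w,i}$ for each $w$. The generic fibre is a quotient of the module induced from one of its weights, and each ordering occurs once in that induced module. So each $M_{\mathbf x}$ is free of rank at most one. The eigenspaces are mutually orthogonal. Hence $\langle f,f\rangle$ is a unit whenever $f$ is a basis of a nonzero $M_{\mathbf x}$.

Suppose $M_{\mathbf x}\neq0$, and that the entries of $\mathbf x$ at $w$ in positions $i$ and $i+1$ lie one in $\mathcal X$ and one in $\mathcal Y$. By (\ref{eq:int}), $\varphi_{w,i}$ maps $M_{\mathbf x}$ injectively to $M_{s_i\mathbf x}$. Such exchanges produce every shuffle of the induced orderings of $\mathcal X$ and $\mathcal Y$. We may therefore assume that the two entries are a given pair $x,y$. Let $f$ and $f'$ be bases of $M_{\mathbf x}$ and $M_{s_i\mathbf x}$, and write $\varphi_{w,i}f=\beta f'$. The adjoint of $\varphi_{w,i}$ is $-\varphi_{w,i}$. Therefore
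$$
\beta^2\langle f',f'\rangle=-\langle f,\varphi_{w,i}^2f\rangle=-d(x,y)\langle f,f\rangle.\qedhere
$$
\end{proof}

\section{Modular forms and patching}\label{sec:patch}

Let $L/L^+$ be a CM extension, unramified at all finite places, with $\zeta_\ell\notin L$ and $4\,|\,[L^+:\Q]$. Let $\pi$ be a regular algebraic, conjugate self-dual, cuspidal representation of $\GL_n(\A_L)$, and put $\bar r=\bar r_\pi$. Let $S_\ell$ be the set of places of $L^+$ above $\ell$, and let $\Sigma$ be a finite set of other finite places. We assume:
\begin{itemize}
\item $\bar r(\Gamma_{L(\zeta_\ell)})$ is adequate,
\item the places in $S_\ell\cup\Sigma$ split in $L$,
\item $\pi$ is Iwahori-spherical above $S_\ell\cup\Sigma$, and unramified elsewhere,
\item for $w\in\Sigma$, we have $q_w\equiv1$ (mod $\ell^b$), and $\bar r$ is trivial at the places above $w$.
\end{itemize}
Since $\zeta_\ell\notin L$, there is a further split place $v_0$ with $q_{v_0}\not\equiv1$ (mod $\ell$). Put
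$$
P=S_\ell\cup\{v_0\},\qquad S=P\cup\Sigma.
$$
We identify each split place with a chosen place of $L$ above it.

For $v\in S_\ell$, let $R_v$ be the semistable lifting ring with the Hodge-Tate weights of $r_\pi$. For the other $v\in S$, let $R_v$ be the full lifting ring. Extend $r_\pi$ to the group $\mathcal G_n$ of [CHT]. Let $R$ be the universal ring for $\mathcal G_n$-valued deformations of $\bar r$ which have the same multiplier, are unramified outside $S$, and are of type $R_v$ at $v\in S$. A choice of universal lift makes $R$ an algebra over $R^{\mathrm{loc}}=\widehat\bigotimes_{v\in S}R_v$.

\subsection{Algebraic modular forms on a unitary group}

Let $G$ be the group over $\OO_{L^+}$ defined by ${}^tg^c\,g=1$. It is compact at infinity and reductive at all finite places. At split places we identify it with $\GL_n$. Let $U=\prod U_v$, where $U_v=J_v$ for $v\in S$ and $U_v=G(\OO_{L_v^+})$ otherwise. The pro-order of $J_{v_0}$ is prime to $\ell$. Hence, for every open $U'\subset U$, the finite groups
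$$
\Gamma_g=G(L^+)\cap gU'g^{-1}
$$
have order prime to $\ell$.

The weight of $\pi$ gives an irreducible algebraic representation of $G(L^+\otimes\Q_\ell)$ over $E$. Let $W$ be a lattice in it, stable under $G(\OO_{L^+}\otimes\Z_\ell)$. For each $w\in\Sigma$ choose a character $\chi_w$ of $J_w$ as in \S\ref{sec:sho}, and put $\chi=\prod\chi_w$. For $*\in\{1,\chi\}$, let $\mathcal A^*(U')$ be the module of functions
$$
f:G(L^+)\backslash G(\A_{L^+}^\infty)\rightarrow W,\qquad f(gu)=*(u)\,u_\ell^{-1}f(g)\quad(u\in U').
$$
Let $H^*$ be the localization of $\mathcal A^*(U)$ at the maximal ideal attached to $\bar r$, in the algebra of unramified Hecke operators at split places. The ring $R$ acts on $H^*$ through this algebra. By base change and multiplicity one [Lab, Corollaire 5.3, Th\'eor\`emes 5.4 and 5.9],
\begin{equation}\label{eq:mult}
H^*\otimes\bar E={\bigoplus}_{\pi'}\ \bigotimes_{v\in P}(\pi'_v)^{J_v}\otimes\bigotimes_{w\in\Sigma}(\pi'_w)^{J_w,*}.
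\end{equation}
Here $\pi'$ runs over the conjugate self-dual cuspidal representations of the weight of $\pi$, unramified outside $S$, with $\bar r_{\pi'}\simeq\bar r$. Each occurs once, and $R$ acts on its summand through $r_{\pi'}$.

\subsection{A pairing}\label{sec:pair}

We will use levels $U'$ which differ from $U$ at a set $Q$ of split places outside $S$. For $v\in Q$, the group $U'_v$ lies in the standard parahoric of some type $(n-d_v,d_v)$. It is the kernel of the map to the maximal $\ell$-power quotient of the residual units given by the determinant of the second block.

The map $\theta(g)=g^c={}^tg^{-1}$ is an automorphism of $G$. Define $a\in G(\A_{L^+}^\infty)$ by
$$
a_v=w_0\quad(v\in S),\qquad a_v=\diag(\varpi_v1_{n-d_v},1_{d_v})\quad(v\in Q),
$$
and $a_v=1$ elsewhere. Then $aU'a^{-1}=\theta(U')$. So $h^\dagger=a^{-1}\,{}^th\,a$ is an anti-automorphism preserving $U'$.

The twist of $W\otimes E$ by $\theta$ is its dual. Fix a non-degenerate $\OO$-valued form on $W$ with $(gx,\theta(g)y)=(x,y)$, and choose $c_0$ such that $\ell^{c_0}$ kills the cokernel of $W\rightarrow W^\vee$. Write $(hf)(g)=h_\ell f(gh)$. On $\mathcal A^1(U')$ put
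$$
\langle f,f'\rangle_0=\sum_{g\in G(L^+)\backslash G(\A_{L^+}^\infty)/U'}|\Gamma_g|^{-1}\big(f(g),(af')(\theta g)\big).
$$
Evaluation at the representatives $g$ identifies $\mathcal A^1(U')$ with $\bigoplus W^{\Gamma_g}$, and the $|\Gamma_g|$ are units. So the map from $\mathcal A^1(U')$ to its dual has cokernel killed by $\ell^{c_0}$, whatever $Q$ is.

The sum is an integral against a Haar measure. A change of variables shows that the adjoint of $[U'hU']$ is $[U'h^\dagger U']$. Thus the unramified Hecke operators at split places are self-adjoint, and so are the double cosets of diagonal matrices at $Q$. Let $e$ be the product of the sign idempotents in the finite Hecke algebras at $v\in P$. It is defined after inverting $\ell$, and it too is self-adjoint. Finally put
$$
\langle f,f'\rangle=\Big\langle f,\prod_{w\in\Sigma}T_{w,w_0}f'\Big\rangle_0.
$$
The $T_{w,w_0}$ are invertible, so this pairing has all the properties just listed. By (\ref{eq:w0}), it also makes $T_{w,i}$ and $X_{w,j}$ self-adjoint for $w\in\Sigma$.

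\subsection{The patched modules}

\begin{prop}\label{prop:patch}
There are a power series ring $S_\infty$ over $\OO$ with augmentation ideal $\mathfrak a$, a power series ring $R_\infty$ over $R^{\mathrm{loc}}$ with $\dim R_\infty=\dim S_\infty$, a local homomorphism $S_\infty\rightarrow R_\infty$, an $R^{\mathrm{loc}}$-algebra surjection $R_\infty/\mathfrak a\rightarrow R$, and $R_\infty$-modules $M^1$ and $M^\chi$, such that:
\begin{itemize}
\item[(a)] $M^*$ is finite free over $S_\infty$, and $M^*/\mathfrak aM^*\simeq H^*$ over $R_\infty$.
\item[(b)] $M^1/\lambda\simeq M^\chi/\lambda$ over $R_\infty$.
\item[(c)] The actions on $H^1$ of $\HH_\Sigma$, and of the finite Hecke algebras at $P$, lift to commuting $R_\infty$-linear actions on $M^1$. For $w\in\Sigma$, the polynomial $\prod_i(Y-X_{w,i})$ acts as $\det(Y-\Phi_w)$.
\item[(d)] $M^1[1/\ell]$ has a perfect $S_\infty[1/\ell]$-bilinear pairing for which $e$, the elements of $R_\infty$, and the $T_{w,i}$ and $X_{w,j}$ with $w\in\Sigma$ are self-adjoint.
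\end{itemize}
\end{prop}

\begin{proof}
We use Thorne's Taylor-Wiles systems. See [Th1, Propositions 4.4, 5.9, 5.12 and the proofs of Theorems 6.8 and 8.6], with the correction in [Th2, \S7]. The construction takes place at the auxiliary primes, and it needs only adequacy, $\zeta_\ell\notin L$, and the absence of $\ell$-torsion in the $\Gamma_g$. It gives an integer $h$ and, for every $N\geq1$, the following objects.
\begin{itemize}
\item A set $Q_N$ of $h$ places, a level $U_N$ as in \S\ref{sec:pair}, and a group $\Delta_N$ of diamond operators. The group is a product of $h$ cyclic $\ell$-groups of order at least $\ell^N$.
\item A deformation ring $R_N$ over $\OO[\Delta_N]$, whose quotient by the augmentation ideal is $R$. If $\mathcal T$ is the power series ring in $n^2|S|$ framing variables, then $R_N\widehat\otimes\mathcal T$ is a quotient of the power series ring $R_\infty$ over $R^{\mathrm{loc}}$ in $h-[L^+:\Q]n(n-1)/2$ variables.
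\item Direct summands $H_N^*$ of $\mathcal A^*(U_N)$, free over $\OO[\Delta_N]$, whose coinvariants are identified with $H^*$ by operators at $Q_N$. The ring $R_N$ acts on them through the unramified Hecke operators, and $H_N^1/\lambda=H_N^\chi/\lambda$ as $R_N$-modules.
\end{itemize}
The summand $H_N^*$ is a localization with respect to a commutative algebra. This algebra is generated by unramified Hecke operators, by double cosets of diagonal matrices at $Q_N$, and by inverses of such operators. By \S\ref{sec:pair}, $H_N^1$ is therefore an orthogonal direct summand, on which $R_N$ and $\Delta_N$ act by self-adjoint operators. The formula
$$
(f,f')\mapsto{\sum}_{\delta\in\Delta_N}\langle\delta f,f'\rangle\,\delta^{-1}
$$
defines an $\OO[\Delta_N]$-bilinear pairing on $H_N^1$. The $\OO[\Delta_N]$-dual of a module is the same as its $\OO$-dual. Hence the Gram matrix $B_N$ satisfies $B_NB_N'=\ell^{c_0}$ for some matrix $B_N'$ over $\OO[\Delta_N]$. The identity in (c) holds on $H_N^1$, by local-global compatibility and because $H_N^1$ is torsion-free.

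Let $S_\infty$ be the power series ring over $\mathcal T$ in $h$ variables. Then $\dim S_\infty=\dim R_\infty$, and $\mathcal T[\Delta_N]=S_\infty/\mathfrak b_N$ for ideals $\mathfrak b_N$ tending to zero. Lift $S_\infty\rightarrow R_N\widehat\otimes\mathcal T$ to $R_\infty$, and choose bases of $H_N^*\otimes\mathcal T$ lifting fixed bases of $H^*$. All the ring maps, actions and identifications above, together with $B_N$ and $B'_N$, are now described by a fixed finite number of elements of the compact rings $S_\infty$, $R_\infty$ and $R$. Pass to a convergent subsequence. The required relations hold modulo $\mathfrak b_N$ at stage $N$, so they hold in the limit.
\end{proof}

\section{Congruences}

We keep the notation of \S\ref{sec:patch}. Write $R_\infty=B\widehat\otimes R_\Sigma$, where $R_\Sigma=\widehat\bigotimes_{w\in\Sigma}R_w$ and $B$ is a power series ring over $\widehat\bigotimes_{v\in P}R_v$. By [BLGHT, Lemma 3.3], the irreducible components of $R_\infty$ are the products $C\times D$ of components of $B$ and of $R_\Sigma$, and these in turn are products of local components.

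Call $D$ unipotent if $D=\prod_wD_{\nu_w}$, and put $m(D)=\prod_wm(\nu_w)$. Let $D_{\St}$ be the component with all $\nu_w=(n)$, and let $D_\chi=\prod_wD_{\chi_w}$. Put $m(C)=\prod_{v\in P}m(\nu_v)$, where $\nu_v$ is the generic Jordan type of the monodromy on the $v$-factor of $C$. For unipotent $D$, define
$$
\ZZ(D)=\{C:\ C\times D\subset\mathrm{Supp}\,M^1\}.
$$
Define $\ZZ(D_\chi)$ in the same way with $M^\chi$. We aim to show that $\ZZ(D)$ is independent of $D$.

\subsection{Generic ranks}

\begin{lem}\label{lem:rank}
The support of $M^1$ is a union of components $C\times D$ with $D$ unipotent. On each of them $M^1$ has generic rank $m(C)m(D)$, and the generic fibre of $eM^1[1/\ell]$ is an absolutely irreducible $\HH_\Sigma$-module. The support of $M^\chi$ is a union of components $C\times D_\chi$, and its generic rank there is $m(C)$.
\end{lem}

\begin{proof}
By Proposition \ref{prop:patch}(a), $M^*$ is maximal Cohen-Macaulay, so its support is a union of components. Such a component is finite over $\Spec S_\infty$ and of the same dimension. It therefore contains a point $x$ above $\mathfrak a$, which comes from some $\pi'$ in (\ref{eq:mult}). This forces $D$ to be unipotent if $*=1$, and to be $D_\chi$ if $*=\chi$.

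The local components of $r_{\pi'}$ are pure. So $R_\infty$ is regular at $x$, by [BLGGT, Lemma 1.3.2] and [All, Theorem 1.2.7]. By the Auslander-Buchsbaum formula $M^*$ is free at $x$, and its geometric fibre is the $\pi'$-summand of (\ref{eq:mult}). The ranks now follow from \S\ref{sec:sho} and Lemma \ref{lem:pure}.

The geometric fibre of $eM^1[1/\ell]$ at $x$ is $\bigotimes_{w\in\Sigma}(\pi'_w)^{J_w}$, which is irreducible. By Burnside's theorem and Nakayama's lemma, $\HH_\Sigma$ spans the endomorphisms of $eM^1_x$ over $R_{\infty,x}$. The same is then true at the generic point.
\end{proof}

\subsection{Raising the level}

\begin{prop}\label{prop:raise}
$\ZZ(D)\subset\ZZ(D_{\St})$ for every unipotent $D$.
\end{prop}

\begin{proof}
Let $C\in\ZZ(D)$, and suppose $\nu_w\neq(n)$ for some $w$. Choose a closed point $z$ of the generic fibre of $C\times D$ as follows. On $C$ take a regular point of $B$, such as the one found in Lemma \ref{lem:rank}. At $w$ take the point of Lemma \ref{lem:comp}(b). At the other places in $\Sigma$ take good points of the families (\ref{eq:fam}). By Lemma \ref{lem:node}, the completed local ring of $R_\infty$ at $z$ has the form
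$$
\widehat R=E'[[s,t,y_1,\ldots,y_r]]/(st),\qquad s=x_{w,j}-q_wx_{w,i}.
$$
The branch $t=0$ belongs to $C\times D$. The branch $s=0$ belongs to $C\times D'$, where $D'$ has fewer Jordan blocks than $D$. By induction, it is enough to prove $C\in\ZZ(D')$. Suppose this is false.

Let $M$ be the completion of $eM^1[1/\ell]$ at $z$. It is a nonzero maximal Cohen-Macaulay $\widehat R$-module, and its only associated prime is $(t)$. So $s$ is injective on $M$, and hence $tM=0$. Thus $M$ is a finite free module over the regular local ring $A=\widehat R/(t)$. Its generic fibre is absolutely irreducible by Lemma \ref{lem:rank}.

Let $\widehat S$ be the completion of $S_\infty$ at the image of $z$. Then $M^1\otimes_{S_\infty}\widehat S$ is the direct sum of the completions of $M^1$ at the points above. Since $R_\infty$ and $e$ are self-adjoint, $M$ is an orthogonal direct summand. So the pairing of Proposition \ref{prop:patch}(d) gives an isomorphism of $A$-modules
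$$
M\simeq\Hom_{\widehat S}(M,\widehat S)=\Hom_A\big(M,\Hom_{\widehat S}(A,\widehat S)\big).
$$
The ring $A$ is finite over $\widehat S$, because it acts faithfully on $M$. Both rings are regular of the same dimension. Hence $\Hom_{\widehat S}(A,\widehat S)$ is the dualizing module of $A$, and is free of rank one. A choice of generator gives a perfect $A$-bilinear pairing on $M$, for which the generators $T_{w',i}$ and $X_{w',j}$ of $\HH_\Sigma$ are still self-adjoint.

By Proposition \ref{prop:patch}(c), all assumptions of Lemma \ref{lem:parity} now hold. Let $\mathcal X$ be the set of eigenvalues at $w$ joined to $x_{w,i}$ by a chain of unbroken links, and let $\mathcal Y$ be the rest. The only link between $\mathcal X$ and $\mathcal Y$ is the broken one. So $d(x,y)$ is a unit for all other pairs, while
$$
d(x_{w,i},x_{w,j})=-s\,(q_wx_{w,j}-x_{w,i}).
$$
The last factor is a unit, since $q_w^2\neq1$ in $E'$. By Lemma \ref{lem:parity}, $s$ is a unit times a square in $A$. This is impossible, as $s\in\m_A\setminus\m_A^2$.
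\end{proof}

\subsection{Lowering the level}

\begin{thm}\label{thm:indep}
$\ZZ(D)=\ZZ(D_{\St})$ for every unipotent $D$.
\end{thm}

\begin{proof}
We compare top-dimensional cycles on the special fibre of $R_\infty$. The cycle of $M^*/\lambda$ is the reduction of the cycle of $M^*$, and the special fibre of $C\times D$ has cycle $[\bar C]\otimes[\bar D]$. See [EG, \S2.2] or [Sho, \S2.3]. Put
$$
z(D)={\sum}_{C\in\ZZ(D)}m(C)[\bar C].
$$
Lemma \ref{lem:rank}, Proposition \ref{prop:patch}(b) and Theorem \ref{thm:sho} give
$$
{\sum}_Dm(D)\,z(D)\otimes[\bar D]=z(D_\chi)\otimes[\bar D_\chi]={\sum}_Dm(D)\,z(D_\chi)\otimes[\bar D],
$$
where $D$ runs over the unipotent components. By Lemma \ref{lem:comp}(d), some component of $[\bar D_{\St}]$ occurs in no other $[\bar D]$. Comparing its coefficients, we get $z(D_\chi)=z(D_{\St})$. Therefore
$$
{\sum}_Dm(D)\big(z(D_{\St})-z(D)\big)\otimes[\bar D]=0.
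$$
By Proposition \ref{prop:raise} every term is effective, so every term is zero. Each $[\bar C]$ is a nonzero effective cycle. Hence the inclusions $\ZZ(D)\subset\ZZ(D_{\St})$ are equalities.
\end{proof}

\subsection{Proof of Theorem A}

If $F$ is totally real, let $F'$ be a quadratic CM extension linearly disjoint from the field cut out by $\bar r_\pi$ and $\zeta_\ell$. Otherwise let $F'=F$. By [CHT, Lemma 4.1.4], there is an algebraic character $\psi$ such that $\pi_{F'}\otimes\psi$ is conjugate self-dual. Twisting does not affect adequacy.

Let $v\nmid\ell$. The lifting ring at $v$ is reduced and flat, with finitely many components. So some open subgroup of $I_v$ acts unipotently on the universal lift. By [CHT, Lemma 4.1.2], there are solvable totally real extensions $L^+$ of $(F')^+$ with arbitrarily large prescribed completions at finitely many places, and linearly disjoint from any given field. We can therefore choose $L=F'L^+$ and $\Sigma$ such that:
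\begin{itemize}
\item $\pi_L\otimes\psi$ satisfies the assumptions of \S\ref{sec:patch},
\item $r_L=r|_{\Gamma_L}\otimes\psi$ is unramified outside $S_\ell\cup\Sigma$, and at $w\in\Sigma$ it is a point of the union of the unipotent components,
\item restriction and twisting map each $C_v(\pi)$ to the semistable lifting spaces over $L$.
\end{itemize}
The image of $C_v(\pi)$ is irreducible and contains the regular point given by $\pi_L\otimes\psi$. So it lies in the component through that point.

The pairing $r_L^c\simeq r_L^\vee\otimes\epsilon^{1-n}$ is unique up to a scalar. It is thus symmetric or antisymmetric, and the sign can be read off modulo $\m_A$. So $r_L$ extends to a $\mathcal G_n$-valued deformation with the right multiplier [CHT, Lemma 2.1.1]. We get a map $R\rightarrow A$. It factors through the quotient $R'$ defined by the components of $\pi_L\otimes\psi$ at $P$ and by the unipotent components at $\Sigma$. At $v_0$, the component in question consists of the unramified lifts.

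Let $C$ be the component of $B$ determined by $\pi_L\otimes\psi$. It belongs to $\ZZ(D)$ for one unipotent $D$, hence for all of them by Theorem \ref{thm:indep}. Therefore
$$
\Spec R'\subset\mathrm{Supp}\,M^1\cap\Spec R=\mathrm{Supp}\,H^1.
$$
It follows that $R'$ is finite over $\OO$, and that all its points in characteristic zero are automorphic. If $A=\OO$, then $r$ is automorphic by solvable descent [BLGGT, Lemma 2.2.2].

In general, let $A_0\subset A$ be the closed subalgebra generated by the traces. By Carayol's theorem it is a quotient of a universal deformation ring, and $r$ can be defined over it. Let $\mathfrak p$ be a prime of $A_0$ containing $\lambda$. As $R'$ is finite, the traces of $\Gamma_L$ in $A_0/\mathfrak p$ lie in $k$. So $r$ modulo $\mathfrak p$ is isomorphic to $\bar r_\pi$ on $\Gamma_L$, and has finite image on $\Gamma_F$. All its traces are then algebraic over $k$, whence $A_0/\mathfrak p=k$. Thus $A_0/\lambda$ is Artinian, and $A_0$ is finite over $\OO$. \qed

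\section{Descent to $\GSp(4)$}

\subsection{Proof of Theorem B}

We follow the method of [KW]. All lifts in this subsection are $\sG$-valued, with abelianization $\mathrm{ab}\circ r_\pi$.

\begin{lem}\label{lem:type}
For $w\in\Sigma$, the lifting ring at $w$ has a component through $\rho_w$ all of whose pure points restrict to $\rho_w$ on $I_w$, up to isomorphism.
\end{lem}

\begin{proof}
The generic fibre of the lifting ring is equidimensional of dimension $\dim\sG'$ [BG, Theorem 3.3.3]. Let $Z$ be the centralizer of $\rho_w(I_w)$ in $\sG'_E$, and let $\phi$ be a Frobenius element. Let $z$ vary in the formal neighbourhood of $1$ in $Z$, and $g$ in a formal slice in $\sG'_E$ transversal to $Z$. Consider the deformation of $\rho_w$ which is $g\rho_wg^{-1}$ on $I_w$ and sends $\phi$ to $g\rho_w(\phi)zg^{-1}$. It is defined over a power series ring over $E$ of dimension $\dim\sG'$, and is injective on tangent spaces. This ring is therefore the quotient of the completed local ring at $\rho_w$ by a minimal prime. The corresponding component has generic inertial type $\rho_w|_{I_w}$. Now apply Lemma \ref{lem:pure}.
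\end{proof}

Let $S$ be a finite set containing $\Sigma$, the places above $\ell$, and the ramified places of $\pi$. At $w\in\Sigma$ take the component of Lemma \ref{lem:type}. At the other $v\in S$ take a component through $r_\pi|_{\Gamma_{F_v}}$, in the potentially semistable lifting ring if $v|\ell$. In that case it maps to $C_v(\pi)$, by irreducibility. Let $\mathsf R$ be the universal ring for deformations which are unramified outside $S$ and lie on these components.

By [BG, Proposition 4.2.6], $\dim\mathsf R\geq1$ provided that the Hodge types are regular, $\bar r_\pi$ is odd, and $H^0(\Gamma_F,(\mathfrak g')^\vee(1))=0$, where $\mathfrak g'=\mathrm{Lie}\,\sG'_k$. The first condition is clear. In the symplectic case, oddness means that $\mu$ is $-1$ on complex conjugations, which is part of [BLGGT, Theorem 2.1.1]. In the orthogonal case it means that complex conjugations have trace $\pm1$, which is proved in [Ta2]. As $\ell$ is odd, $\mathfrak g'$ is a self-dual direct summand of $\mathfrak{gl}_n$ containing no nonzero scalar. So the third condition follows from the irreducibility of $\bar r_\pi$ on $\Gamma_{F(\zeta_\ell)}$.

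Since $\mathfrak g'$ is a direct summand, the tangent space of $\mathsf R$ injects into $H^1(\Gamma_F,\mathfrak{gl}_n)$. So $\mathsf R$ is a quotient of a deformation ring for $\GL_n$, and is topologically generated by traces. By Theorem A it is finite over $\OO$. Being of positive dimension, it has a $\bar\Z_\ell$-point, and this point is automorphic by Theorem A again. Its local components are pure, so Lemma \ref{lem:type} gives the required types at $\Sigma$. Outside $S$, both representations lie on the unramified component. \qed

\subsection{Proof of Theorem C}

We use the following consequences of Arthur's multiplicity formula [GeT]; see also [BCGP, \S2.9]. If $\rho_{\Pi,\ell}$ is irreducible, then $\Pi$ is of general type. That is, it transfers to a cuspidal $\pi$ on $\GL_4$ of symplectic type with multiplier $\omega$, compatibly with the local correspondence of [GaT]. Conversely, let $\pi$ be regular algebraic, cuspidal, and of symplectic type with multiplier $\omega$. Then every member of the associated global $L$-packet is cuspidal automorphic, with central character $\omega$.

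Apply Theorem B to the transfer $\pi$ of $\Pi$, with $\mu=\omega\epsilon^{-3}$. We get $\widetilde\pi\simeq\widetilde\pi^\vee\otimes\omega$, and $\widetilde\pi_\infty\simeq\pi_\infty$ because the weights agree. At a real place the parameter is a sum of two distinct irreducible two-dimensional representations of determinant $\omega_v$. It preserves no non-degenerate symmetric form with multiplier $\omega_v$. Hence $\widetilde\pi$ is of symplectic type. Take $\widetilde\Pi_\infty=\Pi_\infty$, and take any member of the local packet at $w\in\Sigma$. It remains to find, for each finite $v\notin\Sigma$, a member with $K_v$-fixed vectors.

Let $V$ be the Weil-Deligne representation on the common component of $r_\pi$ and $r_{\widetilde\pi}$ at $v$. By Lemma \ref{lem:pure}, the two conductors agree. We have $V\simeq V^\vee\otimes\mu$ at every closed point. Comparing traces on the cokernels of the $N^j$, we get the same for the generic Frobenius-semisimplification (\ref{eq:gen}). So $\delta\mapsto\delta^\vee\otimes\mu$ permutes its summands. A fixed summand has constant $a_i$, as one sees from its determinant. Hence (\ref{eq:gen}) has the form
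$$
\phi_0\oplus{\bigoplus}_i\Big(\delta_i\otimes\mathrm{unr}(a_i)\ \oplus\ \delta_i^\vee\mu\otimes\mathrm{unr}(a_i^{-1})\Big),
$$
with $\phi_0$ constant. By Lemma \ref{lem:pure}, the parameters of $\pi_v$ and $\widetilde\pi_v$ are specializations of this, up to the normalizing twist. The summand $\phi_0$ is symplectic, since the whole sum and the hyperbolic part are. Moreover, a $\GSp_4$-parameter is determined by its four-dimensional representation and its similitude [GaT, Lemma 6.1]. So both parameters factor through the dual of one Levi subgroup $M\subset\GSp_4$, and they differ by an unramified character $\eta$ of $M(F_v)$.

Both parameters are essentially tempered. The two packets therefore consist of the constituents of $\Ind(\tau)$ and of $\Ind(\tau\otimes\eta)$ respectively, where $\tau$ runs over a packet for $M$. Choose $\tau$ such that $\Pi_v$ occurs in $\Ind(\tau)$. As $\eta$ is trivial on compact subgroups, Mackey's formula gives
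$$
\dim\Ind(\tau\otimes\eta)^{K_v}=\dim\Ind(\tau)^{K_v}\neq0.
$$
Let $\widetilde\Pi_v$ be a constituent of $\Ind(\tau\otimes\eta)$ with $K_v$-fixed vectors. For almost all $v$ the packet is a single unramified representation, so $\widetilde\Pi=\otimes\widetilde\Pi_v$ is defined.

For the last assertion of the theorem, take $\rho_w$ unramified, lifting the image of Frobenius to an element of $\GSp_4(\OO)$ with the required similitude. \qed

\subsection{The optimal level}

\begin{lem}\label{lem:min}
Let $w\nmid\ell$, and let $\bar\rho:\Gamma_{F_w}\rightarrow\GSp_4(k)$ have similitude $\bar\mu$, where $\mu$ is unramified. Then $\bar\rho$ has a symplectic lift with similitude $\mu$ and the same Artin conductor.
\end{lem}

\begin{proof}
Every lift has the Swan conductor of $\bar\rho$, so we need only preserve the dimension of the $I_w$-invariants. Let $I'$ be the kernel of $I_w\rightarrow\Z_\ell(1)$. The space of $\bar\rho$ is an orthogonal sum $\bar V_0\oplus\bar V_1$, where $\bar V_0$ is the space of $I'$-invariants. The summand $\bar V_1$ has a symplectic lift, because the moduli space of Langlands parameters is flat [DHKM, Theorem 4.1]. As $\ell$ is odd, a twist makes the similitude equal to $\mu$. This lift has no $I_w$-invariants.

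On $\bar V_0$, a generator $\sigma$ of $\Z_\ell(1)$ is unipotent, say with blocks of sizes $m_i$. Put $V_0=\bigoplus\OO[\sigma]/(\sigma-1)^{m_i}$. Every endomorphism of the $\sigma$-module $\bar V_0$ lifts to $V_0$. Also, $V_0$ is isomorphic to its dual and to its pullback along $\sigma\mapsto\sigma^{q_w}$. So the symplectic form lifts to a $\sigma$-invariant form, which we antisymmetrize. Likewise Frobenius lifts to some $\Phi_0$ with $\Phi_0^{-1}\sigma\Phi_0=\sigma^{q_w}$. Let $\Phi_0^*$ be its adjoint. Then $u=\mu(\mathrm{Frob}_w)^{-1}\Phi_0^*\Phi_0$ is self-adjoint, commutes with $\sigma$, and is $1$ modulo $\lambda$. The pair $(\Phi_0u^{-1/2},\sigma)$ is the lift we want.
\end{proof}

\begin{proof}[Proof of the Corollary]
Part (a) is Theorem C, with the lifts of Lemma \ref{lem:min} at all ramified places prime to $\ell$. For (b), it is then enough to find a congruent form which is unramified above $\ell$.

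Choose a place $u\nmid\ell$ at which $\bar\rho_{\Pi,\ell}$ is trivial and $q_u\equiv1$ (mod $\ell$). The trivial representation has a symplectic lift with Frobenius $\diag(1,q_u,q_u^2,q_u^3)$ and regular unipotent inertia. By Theorem C we may therefore assume that $\Pi_u$ is a twist of the Steinberg representation. Let $G$ be the inner form of $\PGSp_4$ which is compact at infinity and split at all finite places except possibly $u$.

We use the Jacquet-Langlands transfer for forms of general type ([RW]; see also [Ish]). It moves $\Pi$ to $G$. Conversely, an automorphic representation of $G$ either has a reducible Galois representation, or transfers to a cusp form on $\PGSp_4$ in the cohomological discrete series, which is unramified at the split places where the original is.

Let $K_\ell=\prod_{v|\ell}\PGSp_4(\OO_{F_v})$. Fix a level away from $\ell$ at which the transfer of $\Pi$ has fixed vectors, small enough that the arithmetic stabilizers are trivial. Algebraic modular forms on $G$ of this level, localized at $\bar\rho_{\Pi,\ell}$, are an exact functor of the coefficient $K_\ell$-module. This functor is nonzero. So it is nonzero on some irreducible module $\bar W$ over $k$.

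The module $\bar W$ factors through the product of the groups $\PGSp_4$ over the residue fields. This is a finite subgroup of $\prod_{F\hookrightarrow E}\PGSp_4(k)$. Restriction of regular functions to a finite subgroup is surjective. Hence $\bar W$ is a constituent of an algebraic representation, and therefore of the reduction of some irreducible algebraic representation $\xi$ in characteristic zero. By exactness, $\bar\rho_{\Pi,\ell}$ occurs on $G$ in weight $\xi$ and level $K_\ell$. Transfer back to $\PGSp_4$ and apply (a).
\end{proof}

\end{document}
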